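\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dive}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Irregular pressures in the least action principle]{Irregular pressures in the least action principle for incompressible fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove Brenier's conjecture that the pressure in the relaxed least action principle for the incompressible Euler equations is semiconcave in space. In every dimension there is a measure-preserving bijection of the torus whose pressure, at almost every time, is not in $W^{s,1}$ for any $s>3/2$. In dimension at least two, with doubly stochastic endpoint data, the pressure can be discontinuous at almost every point. As in the counterexamples of \cite{LSW,CI} for Monge's problem, we fix the trajectories first and recover the data from them.
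\end{abstract}

\maketitle

\section{Introduction}
In 1966 Arnold \cite{Ar} described the motions of an ideal incompressible fluid as geodesics in the group of volume-preserving diffeomorphisms. Shortest paths in this group need not exist \cite{Sh}, and Brenier \cite{Br89} introduced the following relaxation. Let $D$ be the torus $\T^d=\R^d/\Z^d$, with Lebesgue measure $\Leb$. A \emph{datum} is a doubly stochastic measure $\gamma$, that is, a measure on $D\times D$ with both marginals equal to $\Leb$. A measure-preserving map $h$ is identified with the datum $(\mathrm{id},h)_\#\Leb$. An \emph{incompressible flow} is a measure $\eta$ on $C([0,1];D)$ under which $\omega(t)$ has law $\Leb$ for every $t$; its datum is the law of $(\omega(0),\omega(1))$. One minimizes the action
\begin{equation}\label{action}
\A(\eta)=\int\int_0^1\frac12|\dot\omega(t)|^2\,dt\,d\eta(\omega)
\end{equation}
among the incompressible flows with a given datum.

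Minimizers exist \cite{Br89} and need not be unique, but they share one pressure \cite{Br93,Br99,AF2}. Precisely, for every datum there is a distribution $p$, unique up to a function of time, such that every minimizer $\eta$ satisfies
\begin{equation}\label{euler}
\int\int_0^1\dot\omega(t)\cdot\frac{d}{dt}\big[w(t,\omega(t))\big]\,dt\,d\eta(\omega)=-\langle p,\dive w\rangle
\qquad\forall w\in C_c^\infty((0,1)\times D;\R^d).
\end{equation}
This is the weak form of $\ddot\omega=-\nabla p$. Brenier \cite{Br99} proved that $\nabla p$ is a locally finite measure, and Ambrosio and Figalli \cite{AF1} improved this to $p\in L^2_{loc}((0,1);BV(D))$; see \cite{DF} for a survey. In the other direction, Brenier \cite{Br13} gave an example in which $p$ is no better than semiconcave in $x$. He conjectured that this is the general situation, namely that $D^2_xp$ is locally bounded from above. The conjecture is natural, since a particle that stays where $p$ is very convex meets a conjugate point and ceases to minimize the action. To our knowledge the result of \cite{AF1} is the best general one, and even the continuity of $p$ in $x$ had not been decided.

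We show that both semiconcavity and continuity fail. The following model, set in the whole plane, explains why. Fix $\beta>0$ and issue particles from every point $x$, uniformly in all directions, with speed $|x|^\beta$. Let them move under the pressure
\begin{equation}\label{cone}
p(x)=-\tfrac12|x|^{2\beta}.
\end{equation}
All particles have zero energy. In two dimensions the invariant measure of an energy level has constant spatial density, so the motion is incompressible. The trajectories are the geodesics of the metric $|x|^{2\beta}|dx|^2$. This is a cone of total angle greater than $2\pi$, so they fan out near the origin and never cease to minimize. For $\beta<1/2$ the pressure has a cusp, and for small $\beta$ its H\"older exponent is small.

Our first result, Theorem \ref{thm:main}, realizes on the torus a large family of pressures of this kind. Our second, Theorem \ref{thm:map}, uses a one-dimensional construction to treat data given by maps. They yield the following statements. In \eqref{i1}--\eqref{i3} we have $d\ge2$, and the conclusion fails on every open set $U$. In \eqref{i4}--\eqref{i5} we have $d\ge 1$, and the conclusion fails for almost every $t$.
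\begin{eqnarray}
\label{i1}
\gamma\text{ doubly stochastic}&\not\Rightarrow& p(t,\cdot)\in C^0(U);\\
\label{i2}
\gamma\text{ doubly stochastic}&\not\Rightarrow& p(t,\cdot)\in W^{1,2+\ep}(U)\cup H^{1+\ep}(U),\quad\forall\ep>0;\\
\label{i3}
\gamma\text{ doubly stochastic}&\not\Rightarrow& D^2_xp(t,\cdot)\text{ is a measure on }U;\\
\label{i4}
h\text{ a measure-preserving bijection}&\not\Rightarrow& p(t,\cdot)\text{ is semiconcave};\\
\label{i5}
h\text{ a measure-preserving bijection}&\not\Rightarrow& p(t,\cdot)\in W^{\frac32+\ep,1}(\T^d),\quad\forall\ep>0.
\end{eqnarray}
Moreover, for $d\ge2$ no modulus of continuity of the pressure holds uniformly over smooth volume-preserving diffeomorphisms $h$, see Corollary \ref{cor:smooth}.

The scheme of the construction comes from the work of Li, Santambrogio and Wang \cite{LSW} and of Colombo and Indrei \cite{CI} on Monge's problem. There one prescribes a degenerate fan of transport rays, imposes a mass balance on the densities, and certifies optimality with a potential. Here the rays are particle trajectories, the mass balance is incompressibility, and in the plane the potential is a Riemannian distance. The two velocity distributions that we use are classical in kinetic theory. For the pressure $|x|^2/2$ they give known minimizers on the disc and on the interval \cite{Br89,BFS}. Our planar metrics are subharmonic metrics in the sense of Reshetnyak \cite{Re}, although we work only with smooth approximations of them.

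Better regularity is known in neighbouring problems. If $h$ is close to the identity in a Sobolev norm of high order, the shortest path is a classical solution of the Euler equations \cite{EM}. For mean field games with a density constraint, which have a single phase, Lavenant and Santambrogio \cite{LS} proved $H^1$ and $L^\infty$ estimates for the pressure under assumptions on the potential. The pressures in Theorem \ref{thm:main} also lie in $H^1\cap L^\infty$. We do not decide whether every pressure is locally bounded, nor whether a discontinuous pressure can arise from a datum given by a map.

\section{Main results}\label{S:main}
On a torus, $|x|$ denotes the distance from $x$ to $0$. Let $G$ be the Green function of $\T^2$, so that
\begin{equation}\label{green}
\Delta G=\delta_0-1,\qquad\int_{\T^2}G=0,\qquad G(x)=\frac1{2\pi}\log|x|+O(1),
\end{equation}
and put $C_0=\sup G\in(0,\infty)$. Given a probability measure $\mu$ on $\T^2$ and a constant $\kappa>0$, we set
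\begin{equation}\label{defp}
\varphi=G*\mu,\qquad p=-\frac{\kappa^2}{2}e^{2\varphi}.
\end{equation}
Thus $\varphi$ is an arbitrary function of mean zero with $\Delta\varphi\ge-1$, and $\varphi\le C_0$.

Suppose first that $\mu$ is smooth. Write $e_\theta=(\cos\theta,\sin\theta)$ and $e_\theta^\perp=(-\sin\theta,\cos\theta)$. We prescribe as \emph{rays} the curves $x:[0,1]\to\T^2$ given by the solutions of
\begin{equation}\label{rays}
\dot x=\kappa e^{\varphi(x)}e_\theta,\qquad\dot\theta=\kappa e^{\varphi(x)}\,\nabla\varphi(x)\cdot e_\theta^\perp .
\end{equation}
Let $\eta_\mu$ be the law of the ray whose initial condition $(x(0),\theta(0))$ is uniformly distributed. The datum will be the joint law of its endpoints. We shall see that $\eta_\mu$ is a minimizer as soon as $\kappa$ is smaller than a constant \emph{independent of $\mu$}. This allows us to pass to singular $\mu$.

\begin{theorem}\label{thm:main}
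There is an absolute constant $\kappa>0$ with the following property. Let $d\ge2$, let $\mu$ be any probability measure on $\T^2$, and let $p$ be as in \eqref{defp}. Then there is a datum on $\T^d$ whose pressure is the time-independent function $p(x_1,x_2)$.
\end{theorem}

\subsection{Obstruction to continuity with doubly stochastic data}
A single atom reproduces the cusp \eqref{cone}.

\begin{corollary}\label{cor:cusp}
Let $d\ge2$ and $0<\alpha\le1/\pi$. There is a datum on $\T^d$ whose pressure is independent of time, belongs to $C^{0,\alpha}$, and does not belong to $C^{0,\alpha+\ep}$ for any $\ep>0$.
\end{corollary}

\begin{proof}
Take $\mu=\pi\alpha\,\delta_0+(1-\pi\alpha)\Leb$, so that $\varphi=\pi\alpha G$. On $\T^2$ the function $p$ is smooth away from $0$. Near $0$ it equals $-|x|^\alpha$ times a smooth positive function.
\end{proof}

Cusps can be placed on a dense set, and this gives \eqref{i1}--\eqref{i3}.

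\begin{corollary}\label{cor:disc}
Let $d\ge2$. There is a datum on $\T^d$ whose pressure $p$ is independent of time and has the following properties.
\begin{enumerate}
\item[(i)] Every representative of $p$ is discontinuous at almost every point.
\item[(ii)] On no nonempty open set does $p$ belong to $W^{1,q}$ with $q>2$, or to $H^s$ with $s>1$.
\item[(iii)] On no nonempty open set is $D^2p$ a Radon measure. In particular, $p$ is nowhere semiconcave.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\{z_i\}_{i\ge1}$ be dense in $\T^2$ and take $\mu=\sum_i2^{-i}\delta_{z_i}$. Since $\varphi\le2^{-i}G(\cdot-z_i)+C_0$, we have $p(x)\to0$ as $x\to z_i$. Since $\varphi\in L^1$, we have $p<0$ almost everywhere. Let $x$ be a Lebesgue point with $p(x)<0$. Every neighbourhood of $x$ contains a set of positive measure on which $p>p(x)/3$, and another on which $p<2p(x)/3$. This proves (i), also on $\T^d$.

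For (ii) and (iii), averaging in $x_3,\dots,x_d$ reduces the matter to $d=2$. Then (ii) follows from (i) and the Sobolev embedding. Suppose that $D^2p$ is a measure on a small square, and let $\zeta\not\equiv0$ be a smooth cutoff supported there. Then $\nu=\partial_1\partial_2(\zeta p)$ is a finite measure, and $\zeta p=\nu((-\infty,x_1]\times(-\infty,x_2])$ almost everywhere. The right-hand side is continuous off countably many lines, which contradicts (i).
\end{proof}

\begin{remark}
Every pressure \eqref{defp} lies in $H^1\cap L^\infty$. Indeed, for smooth $\mu$,
\[
0=\int\Delta e^{2\varphi}\ge4\int|\nabla e^{\varphi}|^2-2\int e^{2\varphi},
\]
and the resulting bound on $e^\varphi$ in $H^1\cap L^\infty$ passes to the limit. Hence the exponents in (ii) are optimal for this family.
\end{remark}

Smoothness of the datum does not restore an a priori estimate. To see this we use two known facts. First, for $d\ge2$ every datum is a weak limit of smooth volume-preserving diffeomorphisms (Brenier and Gangbo \cite{BG}). Second, if data on $\T^d$ converge weakly, then the gradients of their pressures converge in the sense of distributions (Baradat \cite{Ba}).

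\begin{corollary}\label{cor:smooth}
Let $d\ge2$, let $B\subset\T^d$ be a ball, and let $b\in C_c^\infty(0,1)$ have integral $1$. For a smooth volume-preserving diffeomorphism $h$ with pressure $p_h$, put $\bar p_h=\int b(t)p_h(t,\cdot)\,dt$. The functions $\bar p_h$ have no common modulus of continuity on $B$.
\end{corollary}

\begin{proof}
Let $h_n$ converge to the datum of Corollary \ref{cor:disc}, and normalize $\bar p_{h_n}$ to have mean zero on $B$. If there were a common modulus, a subsequence would converge uniformly on $B$. Its limit would have gradient $\nabla p$, contradicting Corollary \ref{cor:disc}(i).
\end{proof}

\subsection{Obstruction to semiconcavity with measure-preserving maps}
For data given by maps we use a second family of rays. Fix a nonzero function $\chi\in C_c^\infty(1/2,1)$ and set
\begin{equation}\label{defPk}
P_k(x)=\frac{x^2}{2}+k^{-3/2}\chi(x)\cos kx,\qquad x\in\R.
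\end{equation}
We always take $k\ge k_0$, with $k_0$ so large that $P_k'\ge1/4$ on $[1/2,\infty)$. For a small constant $\ep_0>0$, the rays are the solutions of
\begin{equation}\label{rays1}
\ddot x=-\ep_0P_k'(x),\qquad t\in[0,1].
\end{equation}
The second derivative of $P_k$ has size $k^{1/2}$. However, the rays are accelerated throughout the oscillating region, so they spend a time of order at most $k^{-1/2}$ in each oscillation. We shall see that they remain minimizing. We approximate the resulting data by interval exchanges and place rescaled copies side by side.

\begin{theorem}\label{thm:map}
Let $d\ge1$. There is a measure-preserving map $h$ of $\T^d$, invertible modulo null sets, whose pressure $p$ depends only on $(t,x_1)$ and has the following property. For almost every $t\in(0,1)$,
\[
p(t,\cdot)\notin W^{s,1}(U)
\]
for every $s>3/2$ and every open set $U$ that meets $\{x_1=0\}$.
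\end{theorem}

\begin{corollary}
For this map and almost every $t$, the function $p(t,\cdot)$ is not semiconcave near any point of $\{x_1=0\}$, and $\Delta p(t,\cdot)$ is not a measure there.
\end{corollary}

\begin{proof}
In either case $\partial_1^2p(t,\cdot)$ would be a measure. Then $p(t,\cdot)$, being a function of $x_1$ alone, would lie locally in $W^{s,1}$ for all $s<2$.
\end{proof}

\begin{remark}
The minimizer constructed in the proof never crosses the boundary of $[-1/2,1/2]^d$. Since every flow in this cube projects to a flow on the torus, it is also a minimizer in the cube. So Theorem \ref{thm:map} holds in the cube as well.
\end{remark}

\section{Proofs}
We also consider flows on compact intervals $D$, with the same definitions; they have total mass $|D|$. The letters $c$ and $C$ denote positive constants independent of $\mu$ and $k$.

It suffices to prove Theorem \ref{thm:main} for $d=2$ and Theorem \ref{thm:map} for $d=1$. Indeed, extend a minimizer to higher dimension by adding coordinates that are independent, uniformly distributed and constant in time. Any competitor projects to a competitor for the original datum with no larger action, so the extension is a minimizer. By Fubini's theorem it satisfies \eqref{euler} with the same $p$.

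We begin with a standard compactness statement.

\begin{lemma}\label{lem:limit}
Let $\eta_n$ be incompressible flows with bounded action. Along a subsequence they converge weakly to an incompressible flow $\eta$, their data converge to the datum of $\eta$, and $\A(\eta)\le\liminf\A(\eta_n)$. If moreover $\A(\eta_n)\to\A(\eta)$, then
\[
\int F(t,\omega(t),\dot\omega(t))\,d\eta_n\longrightarrow\int F(t,\omega(t),\dot\omega(t))\,d\eta\qquad\text{in }L^1(0,1)
\]
for every continuous $F$ with $|F(t,x,v)|\le C(1+|v|^2)$.
\end{lemma}

\begin{proof}
The sublevel sets of $\omega\mapsto\int|\dot\omega|^2$ are compact in $C([0,1];D)$. This gives tightness and lower semicontinuity, and the laws of $\omega(t)$ and of the endpoints pass to the limit. By Skorokhod's theorem we may realize the normalized measures as the laws of random paths $\omega_n$, $\omega$ on one probability space $\Omega$, with $\omega_n\to\omega$ uniformly, almost surely. Then $\dot\omega_n\rightharpoonup\dot\omega$ in $L^2(\Omega\times(0,1))$. If the actions converge, the convergence is strong. Hence $F(t,\omega_n,\dot\omega_n)\to F(t,\omega,\dot\omega)$ in $L^1(\Omega\times(0,1))$.
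\end{proof}

The next two lemmas give the mass balance and the optimality of the rays \eqref{rays}.

\begin{lemma}\label{lem:mass}
Let $\mu$ be smooth and let $p$ be as in \eqref{defp}. The rays \eqref{rays} satisfy $\ddot x=-\nabla p(x)$ and $\frac12|\dot x|^2+p(x)=0$. The flow $\eta_\mu$ is incompressible and satisfies \eqref{euler}.
\end{lemma}

\begin{proof}
We have $|\dot x|=\kappa e^\varphi$ and
\[
\ddot x=\kappa^2e^{2\varphi}\big((\nabla\varphi\cdot e_\theta)e_\theta+(\nabla\varphi\cdot e_\theta^\perp)e_\theta^\perp\big)=\kappa^2e^{2\varphi}\nabla\varphi=-\nabla p.
\]
The divergence in $(x,\theta)$ of the vector field in \eqref{rays} is
\[
\kappa\nabla e^\varphi\cdot e_\theta+\kappa\,\partial_\theta\big(\nabla e^\varphi\cdot e_\theta^\perp\big)=0.
\]
So the uniform distribution of $(x,\theta)$ is preserved, and $x(t)$ has law $\Leb$. After an integration by parts in time, the left-hand side of \eqref{euler} becomes $\int_0^1\int\nabla p\cdot w\,dx\,dt$, as required.
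\end{proof}

\begin{lemma}\label{lem:potential}
There is an absolute constant $\kappa>0$ such that the following holds for every smooth $\mu$. Let $d_g$ be the distance of the metric $g=e^{2\varphi}|dx|^2$ on $\T^2$. Then every $H^1$ path satisfies
\begin{equation}\label{calib}
\int_0^1\Big(\frac12|\dot\omega|^2-p(\omega)\Big)dt\ge\kappa\,d_g(\omega(0),\omega(1)),
\end{equation}
with equality if $\omega$ is a ray.
\end{lemma}

\begin{proof}
Since $\frac12|\dot\omega|^2+\frac12\kappa^2e^{2\varphi}\ge\kappa e^\varphi|\dot\omega|$, the left-hand side of \eqref{calib} is at least $\kappa$ times the $g$-length of $\omega$. Equality holds here for rays. By the Maupertuis--Jacobi principle \cite[\S45]{Ar2}, trajectories of zero energy are reparametrized geodesics of $g$. A ray has $g$-length $\int_0^1\kappa e^{2\varphi}dt\le\kappa e^{2C_0}$. It is therefore enough to show that the injectivity radius $L$ of $g$ is bounded below by an absolute constant.

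We use three estimates. The bound $\varphi\le C_0$ gives
\begin{equation}\label{upper}
d_g(x,y)\le e^{C_0}|x-y|.
\end{equation}
Jensen's inequality and \eqref{green} give
\begin{equation}\label{jensen}
e^{-2\varphi(x)}\le\int e^{-2G(x-y)}\,d\mu(y)\le C\int|x-y|^{-1/\pi}\,d\mu(y).
\end{equation}
Finally, the Gauss curvature of $g$ is
\begin{equation}\label{curv}
K=-e^{-2\varphi}\Delta\varphi\le e^{-2\varphi}.
\end{equation}
Choose a point and a cut point of it at distance $L$, and apply Klingenberg's lemma \cite[Ch.~13, Prop.~2.12]{dC} at both of them. Either they are conjugate along a minimizing geodesic, or they are joined by two minimizing geodesics that together form a smooth closed geodesic of length $2L$.

\smallskip
{\it Case 1: conjugate points.} Let $\sigma:[0,L]\to\T^2$ be the minimizing geodesic, with unit $g$-speed. There is $y\not\equiv0$ with $y''+K(\sigma)y=0$ and $y(0)=y(L)=0$. Since $\max y^2\le L\int(y')^2$ and $\int(y')^2=\int K(\sigma)y^2$, we obtain from \eqref{curv}
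\begin{equation}\label{lyap}
1\le L\int_0^Le^{-2\varphi(\sigma(s))}\,ds.
\end{equation}
Given $z\in\T^2$, let $s_z$ minimize $|\sigma(s)-z|$. By minimality of $\sigma$ and \eqref{upper},
\[
|s-s_z|=d_g(\sigma(s),\sigma(s_z))\le e^{C_0}|\sigma(s)-\sigma(s_z)|\le2e^{C_0}|\sigma(s)-z|.
\]
Hence $\int_0^L|\sigma(s)-z|^{-1/\pi}ds\le CL^{1-1/\pi}$, uniformly in $z$. Now \eqref{jensen} and \eqref{lyap} give $1\le CL^{2-1/\pi}$.

\smallskip
{\it Case 2: a closed geodesic.} Two distinct minimizing geodesics with the same endpoints have no other common point, so the closed geodesic $\sigma$ is simple. If it were contractible, it would bound a disc $V\subset\T^2$. The Gauss--Bonnet formula would then give
\[
2\pi=\int_VKe^{2\varphi}\,dx=-\int_V\Delta\varphi\,dx\le1,
\]
which is false. So one coordinate of $\sigma$, say the first, takes every value in $\T^1$. By \eqref{jensen},
\[
e^{-2\varphi(x)}\le W(x_1):=C\int|x_1-y_1|^{-1/\pi}\,d\mu(y),\qquad\int_{\T^1}W\le C.
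\]
Using Jensen's inequality once more, we conclude that
\[
2L\ge\int W(\sigma_1)^{-1/2}|\dot\sigma_1|\ge\int_{\T^1}W^{-1/2}\ge\Big(\int_{\T^1}W\Big)^{-1/2}\ge c.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\kappa$ be as in Lemma \ref{lem:potential} and let $\mu_n$ be mollifications of $\mu$. Denote by $\varphi_n$, $p_n$, $d_n$ the corresponding functions and distances. We have $\varphi_n\to\varphi$ in $L^1$ and $\varphi_n\le C_0$, so $p_n\to p$ in $L^1$. The flows $\eta_n=\eta_{\mu_n}$ are incompressible, with speeds at most $\kappa e^{C_0}$. By Lemma \ref{lem:limit} we may assume that they converge to an incompressible flow $\eta$, and that their data $\gamma_n$ converge to the datum $\gamma$ of $\eta$.

Let $\eta'$ be any incompressible flow with datum $\gamma$ and finite action. Integrating \eqref{calib} against $\eta'$ and against $\eta_n$ gives
\[
\A(\eta')-\int p_n\ge\kappa\int d_n\,d\gamma,\qquad\A(\eta_n)-\int p_n=\kappa\int d_n\,d\gamma_n.
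\]
By \eqref{upper}, the functions $d_n$ are uniformly bounded and uniformly Lipschitz on $\T^2\times\T^2$. Therefore $\int d_n\,d(\gamma-\gamma_n)\to0$, and
\[
\A(\eta')\ge\limsup_n\A(\eta_n)\ge\liminf_n\A(\eta_n)\ge\A(\eta).
\]
Thus $\eta$ is a minimizer, and the choice $\eta'=\eta$ shows that $\A(\eta_n)\to\A(\eta)$. By Lemma \ref{lem:mass}, the pair $(\eta_n,p_n)$ satisfies \eqref{euler}. Lemma \ref{lem:limit}, with $F=v\cdot(\partial_tw+(v\cdot\nabla)w)$, lets us pass to the limit in that identity. Hence $p$ is the pressure of $\gamma$.
\end{proof}

We turn to Theorem \ref{thm:map}. For a one-dimensional incompressible flow $\eta$ of finite action, define $Q_\eta\in L^1((0,1)\times D)$ by
\begin{equation}\label{defQ}
\int_DQ_\eta(t,x)\psi(x)\,dx=\int|\dot\omega(t)|^2\psi(\omega(t))\,d\eta(\omega),\qquad\psi\in C(D).
\end{equation}
In our example the pressure will be $-Q_\eta$. The first step is to build a minimizer from the rays \eqref{rays1}.

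\begin{lemma}\label{lem:1d}
There is $\ep_0\in(0,1)$ such that for every $k\ge k_0$ there is an incompressible flow $\eta^k$ on $[-1,1]$ which is the only minimizer for its datum and satisfies
\begin{equation}\label{Qk}
Q_{\eta^k}(t,x)=\ep_0\Big(\frac12-P_k(x)\Big).
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: mass balance.} Let $\eta^k$ be the law of the solution of \eqref{rays1} whose initial position and velocity have density
\[
f(x,v)=\frac1\pi\big(\ep_0(1-2P_k(x))-v^2\big)^{-1/2}
\]
where the bracket is positive, and zero elsewhere. This is a function of the energy $v^2/2+\ep_0P_k(x)$, so it is invariant by Liouville's theorem. We have $\{2P_k<1\}=(-1,1)$, and on this interval
\[
\int f\,dv=1,\qquad\int v^2f\,dv=\frac{\ep_0}2(1-2P_k).
\]
So $\eta^k$ is an incompressible flow on $[-1,1]$ and satisfies \eqref{Qk}.

\smallskip
{\it Step 2: an oscillatory integral.} Let $x:[0,1]\to\R$ be any solution of \eqref{rays1}. We claim that $S=\{t:x(t)>1/2\}$ is an interval or is empty. Otherwise $x$ attains a minimum $\le1/2$ between two points of $S$. There $\ddot x\ge0$, so $x\le0$. The value $0$ is excluded, because $x=\dot x=0$ forces $x\equiv0$. Hence $x$ makes a complete excursion into $\{x<0\}$. In that region $\ddot x=-\ep_0x$, so the excursion lasts $\pi/\sqrt{\ep_0}>1$. This contradiction proves the claim.

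On $S$ we have $\ddot x\le-\ep_0/4$. Van der Corput's lemma \cite[Ch.~VIII, \S1.2]{St} states that $|\int_Ie^{i\Phi}|\le C\lambda^{-1/2}$ on any interval $I$ on which the real phase satisfies $|\Phi''|\ge\lambda$. Therefore
\[
\Big|\int_{S\cap[0,t]}e^{i\xi x(s)}\,ds\Big|\le C(\ep_0|\xi|)^{-1/2},\qquad\xi\ne0.
\]
Put $q_k=k^{-3/2}\chi\cos kx$. Since $\hat\chi$ decays rapidly, $\int|\xi|^{3/2}|\hat q_k(\xi)|\,d\xi\le C$. Also $q_k''(x(s))=0$ for $s\notin S$. By Fourier inversion, the function $R(t)=\int_0^t\ep_0P_k''(x(s))\,ds$ satisfies
\[
|R(t)|\le\ep_0+C\ep_0\int\xi^2|\hat q_k(\xi)|(\ep_0|\xi|)^{-1/2}\,d\xi\le\ep_0+C\sqrt{\ep_0}.
\]
We fix $\ep_0$ so that the right-hand side is at most $1/4$.

\smallskip
{\it Step 3: optimality.} Suppose that $\ddot y+\ep_0P_k''(x(t))y=0$ and $y(0)=y(\tau)=0$, with $0<\tau\le1$. Then
\[
\int_0^\tau\dot y^2=\int_0^\tau\dot R\,y^2=-2\int_0^\tau R\,y\dot y\le\frac12\int_0^\tau\dot y^2,
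\]
so $y\equiv0$. Consequently $\partial x(1)/\partial\dot x(0)>0$ along every solution of \eqref{rays1}, and there is at most one solution with given endpoints. The functional $\int_0^1(\frac12\dot\omega^2-\ep_0P_k(\omega))\,dt$ is coercive on paths with fixed endpoints, because $\ep_0<1$. So it has a minimizer, which solves \eqref{rays1}. It follows that each solution of \eqref{rays1} is the unique minimizer between its endpoints.

Integrating this functional against an incompressible flow $\eta'$ on $[-1,1]$ gives $\A(\eta')-\ep_0\int_{-1}^1P_k$. If $\eta'$ has the same datum as $\eta^k$, we deduce that $\A(\eta')\ge\A(\eta^k)$. Equality holds only if $\eta'$ is concentrated on solutions of \eqref{rays1}, and then $\eta'=\eta^k$.
\end{proof}

Next we replace the datum of $\eta^k$ by a map. Part (i) below is Brenier's construction \cite{Br89}, and part (ii) is an elementary case of the stability studied in \cite{Ba}. An \emph{interval exchange} is a map that rearranges finitely many subintervals by translations.

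\begin{lemma}\label{lem:approx}
Let $J$ be a compact interval.
\begin{enumerate}
\item[(i)] Every datum on $J$ has a minimizer, with action at most $2|J|^3$.
\item[(ii)] If $\eta$ is the only minimizer for its datum $\gamma$, there are interval exchanges $h_N$ of $J$, with minimizers $\eta_N$, such that $\eta_N\to\eta$ and $\A(\eta_N)\to\A(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Proof of (i).} By scaling, let $J=[0,1/2]$. Take a pair of points distributed according to the normalized datum, and multiply them by independent random signs. This gives a pair $(X,Y)$ with uniform marginals on $\T^1$. Let $Z$ be uniform on $\T^1$ and independent of $(X,Y)$. Move from $X$ to $Z$ during $[0,1/2]$ and from $Z$ to $Y$ during $[1/2,1]$, along shortest arcs at constant speed. The first displacement is independent of $X$ and the second is independent of $Y$, so the position is uniform at all times. The speed is at most $1$. Folding by $x\mapsto|x|$ and giving the law total mass $1/2$, we get a flow on $J$ with the required datum and action at most $1/4$. A minimizer exists by Lemma \ref{lem:limit}.

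\smallskip
{\it Proof of (ii).} Divide $J$ into $N$ equal intervals $J_a$, and put $m_{ab}=\gamma(J_a\times J_b)$. Both $\sum_bm_{ab}$ and $\sum_am_{ab}$ equal $|J|/N$. So there is an interval exchange $h_N$ that sends a piece of $J_a$ of length $m_{ab}$ into $J_b$, for all $a,b$. Its datum $\gamma_N$ converges to $\gamma$.

Since $\gamma_N(J_a\times J_b)=m_{ab}$, we can couple a path $\omega$ of law $\eta$ with a pair $(X,Y)$ of law $\gamma_N$ so that $X$ lies in the same interval as $\omega(0)$, and $Y$ in the same interval as $\omega(1)$. Applying (i) in each $J_a$, we join $X$ to $\omega(0)$ by an incompressible flow of action at most $2|J|^3N^{-2}$. We join $\omega(1)$ to $Y$ in the same way. Concatenate the three paths, conditionally on their endpoints, and run them in times $1/N$, $1-2/N$ and $1/N$. The result is an incompressible flow with datum $\gamma_N$. Hence any minimizer $\eta_N$ for $\gamma_N$ satisfies
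\[
\A(\eta_N)\le\frac{\A(\eta)}{1-2/N}+\frac{4|J|^3}{N}.
\]
By Lemma \ref{lem:limit}, every limit point of $\eta_N$ has datum $\gamma$ and action at most $\A(\eta)$, so it equals $\eta$. The convergence of the actions follows from lower semicontinuity.
\end{proof}

The last lemma says that, in one dimension, the particles of an invariant interval gain nothing by leaving it. It allows us to place infinitely many examples side by side without knowing their minimizers.

\begin{lemma}\label{lem:local}
Let $J$ be a compact interval and let $\eta$ be a measure on $C([0,1];\R)$ with finite action. Assume that the law of $\omega(t)$ is at most $\Leb$ for every $t$, and equals $\Leb|_J$ for $t=0$ and $t=1$. Then there is an incompressible flow on $J$ with the same endpoint law and with action at most $\A(\eta)$.
\end{lemma}

\begin{proof}
Let $J=[0,\ell]$ and put $F_t(x)=\eta(\{\omega(t)\le x\})$. This function is nondecreasing and $1$-Lipschitz in $x$, and jointly continuous. The path $Y_t=F_t(\omega(t))$ is continuous, has law $\Leb|_J$ at every time, and has the same endpoints as $\omega$.

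Write the quantile function of $\omega(t)$ as $u\mapsto u+a_t(u)$. Then $a_t\in L^2(0,\ell)$, and $a_t$ is nondecreasing because $F_t$ is $1$-Lipschitz. Moreover $\omega(t)=Y_t+a_t(Y_t)$ almost everywhere. Let $B_t$ be a primitive of $a_t$, which is convex. Since $Y_s$ and $Y_t$ have the same law,
\[
\int a_t(Y_t)(Y_t-Y_s)\,d\eta\ge\int\big(B_t(Y_t)-B_t(Y_s)\big)\,d\eta=0.
\]
The same holds with $s$ and $t$ exchanged. Expanding the square of
\[
\omega(t)-\omega(s)=(Y_t-Y_s)+\big(a_t(Y_t)-a_s(Y_s)\big),
\]
we find that both cross terms have nonnegative integral. Hence
\[
\int|Y_t-Y_s|^2\,d\eta\le\int|\omega(t)-\omega(s)|^2\,d\eta.
\]
The action of a continuous path is the increasing limit of the sums $\sum_i|Y_{t_{i+1}}-Y_{t_i}|^2/(2(t_{i+1}-t_i))$ over dyadic partitions. By monotone convergence, the law of $Y$ has action at most $\A(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:map}]
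Let $\psi_k(x)=\chi(x)\cos kx$. In \eqref{Qk} the term $\ep_0(1-x^2)/2$ contributes $O(k^{-2})$ to $\int Q_{\eta^k}\psi_k$, while $\int\psi_k^2\to\frac12\int\chi^2$. After increasing $k_0$, there is therefore $c_0>0$ such that
\[
\Big|\int Q_{\eta^k}(t,x)\psi_k(x)\,dx\Big|\ge2c_0k^{-3/2}\qquad\text{for }k\ge k_0.
\]
For $j\ge1$ put $k_j=2^{j^2}k_0$. Apply Lemma \ref{lem:approx} to $\eta^{k_j}$, and then Lemma \ref{lem:limit} with $F=v^2\psi_{k_j}(x)$. We obtain an interval exchange $h_j$ of $[-1,1]$, a minimizer $\tilde\eta_j$ for it, and a set $E_j\subset(0,1)$ with $|E_j|\le2^{-j}$, such that
\begin{equation}\label{lower}
\Big|\int Q_{\tilde\eta_j}(t,x)\psi_{k_j}(x)\,dx\Big|\ge c_0k_j^{-3/2}\qquad\text{for }t\notin E_j.
\end{equation}

Let $I_j=[2^{-j-1},2^{-j}]$, with centre $b_j$ and half-length $\ell_j=2^{-j-2}$. Transfer $h_j$ and $\tilde\eta_j$ to $I_j$ by the map $x\mapsto b_j+\ell_jx$, multiplying the measure by $\ell_j$. Call the resulting flow $\eta_j$; it is a minimizer on $I_j$. Let $h$ be the odd map of $\T^1=[-1/2,1/2)$ that agrees on each $I_j$ with the transferred map. It is measure-preserving and invertible modulo null sets. Let $\eta$ be the sum of all the $\eta_j$ and of their reflections. This is an incompressible flow on $\T^1$ with datum $h$. Its action $2\sum_j\A(\eta_j)$ is finite by Lemma \ref{lem:approx}(i).

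We check that $\eta$ is a minimizer. Let $\eta'$ be a competitor with finite action. Fold its paths by $x\mapsto|x|$ and divide the measure by $2$. This gives an incompressible flow on $[0,1/2]$ whose datum is the restriction of $h$ and whose action is at most $\A(\eta')/2$. Its restriction to the paths that start in $I_j$ satisfies the hypotheses of Lemma \ref{lem:local}, and so has action at least $\A(\eta_j)$. Summing over $j$ gives $\A(\eta')\ge\A(\eta)$.

Next we compute the pressure. Let $m(t,x)$ be the momentum density of $\eta$, defined as in \eqref{defQ} with $\dot\omega$ in place of $|\dot\omega|^2$. Incompressibility gives $\partial_xm=0$, and by symmetry $m$ is odd in $x$. Thus $m=0$, and \eqref{euler} reads $\partial_x(p+Q_\eta)=0$. Up to a function of time, $p=-Q_\eta$.

Put $\Psi_j(x)=\psi_{k_j}((x-b_j)/\ell_j)$. By the Borel--Cantelli lemma, almost every $t$ lies in only finitely many $E_j$. For almost every $t$, scaling \eqref{lower} therefore gives
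\begin{equation}\label{lower2}
\Big|\int Q_\eta(t,x)\Psi_j(x)\,dx\Big|\ge c_0\,\ell_j^3\,k_j^{-3/2}\qquad\text{for all large }j.
\end{equation}
Fix such a $t$, and suppose that $Q_\eta(t,\cdot)\in W^{s,1}(-r,r)$ for some $r>0$ and $s>3/2$. We may assume $s<2$. For large $j$, the function $Q_\eta(t,x)\chi((x-b_j)/\ell_j)$ has norm at most $M\ell_j^{-2}$ in $W^{s,1}(\R)$, with $M$ independent of $j$. The Fourier transform of $u\in W^{s,1}(\R)$ satisfies $|\hat u(\xi)|\le C_s\|u\|_{W^{s,1}}|\xi|^{-s}$. Taking $\xi=k_j/\ell_j\ge k_j$, we see that the left-hand side of \eqref{lower2} is at most $C_sM\ell_j^{-2}k_j^{-s}$. Hence
\[
k_j^{\,s-3/2}\le C_sMc_0^{-1}\,2^{5j+10}\qquad\text{for all large }j,
\]
which is impossible because $k_j\ge 2^{j^2}k_0$.

This proves the theorem for $d=1$. For $d>1$, an open set $U$ meeting $\{x_1=0\}$ contains a product of an interval $(-r,r)$ and a cube. If $p(t,\cdot)$ belonged to $W^{s,1}(U)$, averaging over the cube would give $Q_\eta(t,\cdot)\in W^{s,1}(-r,r)$, which we have excluded.
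\end{proof}

\end{document}
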